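# Volume forms on finite groups and pointed Hopf algebras over finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a formula for the degree of the volume form of a bicovariant differential calculus on a finite group, given by a real conjugacy class. This completes the classification of the calculi that have both a quantum metric and a volume form. Combining the formula with a criterion in characteristic 2, we prove the conjecture that every finite-dimensional complex pointed Hopf algebra over a non-abelian finite simple group is a group algebra.

## 1. Introduction

A standard bicovariant calculus on a finite group $G$ is given by a conjugation-stable subset $C\subseteq G\setminus\{1\}$. It has a central quantum metric exactly when $C=C^{-1}$ [MT, §4.4]. Its invariant forms make up the Woronowicz exterior algebra $\Lambda(G,C)$, which is the Nichols algebra of the braiding
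$$e_a\otimes e_b\mapsto -e_{aba^{-1}}\otimes e_a .$$
The Hopf quiver calculi of Majid and Tao [MT, §3] lead in the same way to Nichols algebras $\mathcal B(V)$ of arbitrary Yetter–Drinfeld modules. A volume form exists exactly when this algebra is finite-dimensional. The same finiteness question governs the classification of pointed Hopf algebras.

### Previous results

Finite-dimensional Nichols algebras over non-abelian groups were classified for braid-indecomposable sums of at least two simple modules by Heckenberger and Vendramin [HV1, HV2]. Simple modules over solvable groups were treated by Andruskiewitsch, Heckenberger and Vendramin [AHV]. For simple modules over non-solvable groups there is no classification. The transpositions in $S_n$, $n\ge6$, were settled only recently [AAHLRV].

A finite group $G$ *collapses* if $\mathbb CG$ is the only finite-dimensional complex pointed Hopf algebra with group of grouplikes $G$. Equivalently, $\dim\mathcal B(V)=\infty$ for every simple Yetter–Drinfeld module $V$ over $G$ [AFGV1, Lemma 1.4]. It is conjectured that every non-abelian finite simple group collapses [AC, §1.1]. After [AFGV1, AFGV2, CC] and the series of papers culminating in [AC], the conjecture remained open for:

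- $\mathrm{PSL}_2(q)$ with $q\equiv3 \pmod 4$;
- the Steinberg groups;
- $Fi_{22}$, the Baby Monster $B$ and the Monster $M$.

### New results

Call a Yetter–Drinfeld module $V=\bigoplus_g V_g$ **odd** if each $g$ acts on $V_g$ by $-1$. Call it **orthogonal** if it has a nondegenerate invariant symmetric bilinear form $s$ with $s(V_g,V_h)=0$ for $gh\ne1$.

For $C=C^{-1}$, the span of the $e_a$ is odd and orthogonal over $G\times\{\pm1\}$. Here $e_a$ has degree $(a,-1)$, the second factor acts by scalars, and $s(e_a,e_b)=\delta_{ab,1}$.

The braid group acts on tuples of group elements by the Hurwitz moves $\sigma(x,y)=(xyx^{-1},x)$. Let $p(a,b)$ be the proportion of triples in the orbit of $(a,a^{-1},b)$ whose last entry is $b$.

**Theorem A.** *Let $V$ be a simple odd orthogonal Yetter–Drinfeld module over a finite group, with support $X$. Fix $b\in X$. If $\mathcal B(V)$ is finite-dimensional with top degree $N$, then*
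$$\frac{2\dim V}{N}\ \le\ 2-\dim V_b\sum_{a\in X,\ ab\ne ba}\bigl(1-3p(a,b)\bigr),$$
*with equality for Woronowicz exterior algebras. Every summand is at least $1/4$. In particular, $b$ fails to commute with at most seven elements of $X$.*

For transpositions in $S_n$ the formula reads
$$N=\frac{2n(n-1)}{6-n}.$$
This gives the known degrees $4,12,40$ for $n=3,4,5$, and shows why the series stops at $n=6$.

**Theorem B.** *In Theorem A, suppose that $X$ generates the group. Then, as a rack, $X$ is a point, the class of transpositions in $S_3$, $S_4$ or $S_5$, or the class of 4-cycles in $S_4$.*

The Woronowicz algebras of these five racks are known to be finite-dimensional; see [GHV]. They are therefore exactly the real generating conjugacy classes whose calculus has a volume form.

**Theorem C.** *Every non-abelian finite simple group collapses.*

Theorem A rests on a commutator identity for two operators built from the metric. They are modelled on the action of Lusztig's divided powers on a small quantum group. For modules that need not be orthogonal, we derive a criterion from the semisimplification method of [AAHLRV].

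Theorems A and B do not use the classification of finite simple groups. Theorem C uses it, together with the previously settled cases. We do not classify all finite-dimensional Nichols algebras over non-solvable groups.

## 2. Conventions and quoted results

Groups are finite and modules are finite-dimensional. The field is $\mathbb C$ unless stated otherwise. We write $|v|$ for the group degree of a homogeneous vector. The braiding is $c(v\otimes v')=|v|v'\otimes v$.

Let $\mathrm{Sh}(V)$ be the quantum shuffle algebra, with the deconcatenation coproduct. The quantum symmetrizer $\mathfrak S:T(V)\to\mathrm{Sh}(V)$ is a map of braided Hopf algebras. Its image is $\mathcal B(V)$, the subalgebra generated by $V$. If $\mathcal B(V)$ has top degree $N$, then $\dim \mathcal B^N=1$ and the multiplication $\mathcal B^n\times\mathcal B^{N-n}\to\mathcal B^N$ is a perfect pairing [AG].

For $H\le G$, the space $\bigoplus_{h\in H}W_h$ is a Yetter–Drinfeld module over $H$. The Nichols algebra of any of its submodules embeds in $\mathcal B(W)$. Applying the known classifications to simple submodules gives the following facts.

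Suppose that $\dim\mathcal B(W)<\infty$, over an algebraically closed field.

**(Q1)** [HV1], in any characteristic. Let $H$ be generated by two distinct $H$-classes in $\operatorname{supp}W$ that do not commute elementwise. Then both classes have at most four elements.

**(Q2)** [HV2, Theorem 2.5], in any characteristic. No subgroup $H$ is generated by three distinct $H$-classes in $\operatorname{supp}W$ of which no two commute elementwise. Indeed, the associated diagram would be a triangle, and all skeletons of finite type are trees.

**(Q3)** [AHV], over $\mathbb C$. Let a non-cyclic solvable subgroup $H$ be generated by one $H$-class $Y\subseteq\operatorname{supp}W$. Then $|Y|\le7$. If $|Y|=6$, then $Y$ is the rack of transpositions or of 4-cycles in $S_4$.

## 3. Proof of Theorem A

Let $V$ be simple, odd and orthogonal. Put $d=\dim V$ and $\mathcal B=\mathcal B(V)$. Choose a homogeneous basis $v_i$, with degrees $g_i$, and let $v^i$ be the $s$-dual basis. The tensor
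$$r=\sum_i v_i\otimes v^i$$
is symmetric, invariant and of trivial group degree. Since $V$ is odd,
$$cr=-r,\qquad c_1c_2(r\otimes v)=v\otimes r,\qquad c_2c_1(v\otimes r)=r\otimes v. \tag{1}$$
The transposed identities hold for $s$.

Choose an invariant Hermitian product for which the $V_g$ are mutually orthogonal. Then $c$ is unitary. By Schur's lemma, $\langle\,\cdot\,,r\rangle$ is a multiple of $s$. The multiple is positive because $s(r)=d$, so we may rescale to get $s=\langle\,\cdot\,,r\rangle$.

Put $\sigma_i=-c_i$. Let $\pi$ be the orthogonal projection of $V^{\otimes3}$ onto the vectors fixed by $\sigma_1$ and $\sigma_2$. For a unit vector $v$, set
$$\xi=r\otimes v,\qquad \kappa=3\|\pi\xi\|^2-d .$$
By Schur's lemma, $\kappa$ does not depend on $v$. We will prove that $\kappa N=2d$ and then estimate $\kappa$.

### 3.1. Two operators

Define a derivation $E$ of $\mathrm{Sh}(V)$ and an operator $F$ on $T(V)$ by
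$$Ef=rf-fr,\qquad F|_{V^{\otimes n}}=(s\otimes1)\Delta_{2,n-2}-(1\otimes s)\Delta_{n-2,2}.$$
Both are morphisms of Yetter–Drinfeld modules.

**Lemma 1.** *$E$ preserves $\mathcal B$, $F$ descends to $\mathcal B$, and $FE=2\kappa-4$ on $V$.*

*Proof.* Expanding the shuffle products and using (1) gives
$$Ev=(c_2-c_2^{-1})\xi .$$
Put $\tau=\sigma_1\sigma_2$ and $\delta=\sigma_1\sigma_2\sigma_1$. Let $U\subseteq V^{\otimes3}$ be the fixed space of the central braid $\tau^3=\delta^2$. By (1), $\xi\in U$ and $\delta\xi=\tau\xi$.

On $U$ we have $\sigma_1=\tau^2\delta$ and $\sigma_2=\delta\tau^2$. The operator $P=1+\tau+\tau^2$ is three times an orthogonal projection of $U$. Since $(1-\delta)(1+\tau)\xi=0$,
$$Ev=(\tau\delta-\delta\tau^2)\xi=(1-\delta)P\xi .$$
On $U$ we also have
$$\mathfrak S_3=1-\tau^2\delta-\delta\tau^2+\tau+\delta\tau\delta-\delta .$$
Hence $\mathfrak S_3\eta=(1-\delta)P\eta$ whenever $\delta\eta=-\eta$.

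A vector of $PU$ is orthogonal to $P(1-\delta)U$ exactly when it is fixed by $\delta$, and therefore by the whole braid group. The vector $P\xi-3\pi\xi\in PU$ is orthogonal to all braid invariants. So there is $\eta\in(1-\delta)U$ with
$$P\eta=P\xi-3\pi\xi .$$
Then $Ev=\mathfrak S_3\eta\in\mathcal B$. As $E$ is a derivation, it preserves $\mathcal B$.

This argument used only (1) and unitarity, so it also applies to $(V^*,c^t,s)$. The transpose of $F$ is the commutator with $s$ in the shuffle algebra of $(V^*,c^t)$. It therefore preserves the subalgebra generated by $V^*$. The annihilator of that subalgebra is $\ker\mathfrak S$, so $F$ descends to $\mathcal B$.

On $V^{\otimes3}$, the transposes of (1) give $F=(s\otimes1)(c_2-c_2^{-1})$. This is minus the adjoint of $E:V\to V^{\otimes3}$. Also $\langle\tau\xi,\xi\rangle=\langle v\otimes r,r\otimes v\rangle=1$, so $\langle P\xi,\xi\rangle=d+2$. Since $\eta\in T(V)$ represents $Ev$,
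$$\langle FEv,v\rangle=-\langle\eta,(1-\delta)P\xi\rangle=-2\langle P\eta,\xi\rangle=-2\bigl(d+2-3\|\pi\xi\|^2\bigr)=2\kappa-4 .$$
Schur's lemma finishes the proof. ∎

### 3.2. The commutator identity

Define operators $\partial_u$ and $\partial'_u$, linear in $u\in V$, by
$$\Delta_{1,n-1}f=\sum_i v^i\otimes\partial_{v_i}f,\qquad \Delta_{n-1,1}f=\sum_i g_i^{-1}\partial'_{v_i}f\otimes v^i .$$
Then $\partial_uv=\partial'_uv=s(u,v)$ for $v\in V$. For homogeneous arguments,
$$\begin{aligned}\partial_u(ff')&=(\partial_uf)f'+f\,\partial_{|f|^{-1}u}f',\\ \partial'_u(ff')&=(\partial'_uf)f'+(|u|f)\,\partial'_uf' .\end{aligned}\tag{2}$$
In $\mathrm{Sh}(V)$ we have $\partial_ur=u$ and $\partial'_ur=-u$. Hence
$$[\partial_u,E]f=uf-f\,(|f|^{-1}u),\qquad [\partial'_u,E]f=-uf+(|u|f)\,u. \tag{3}$$

Multiplicativity of the coproduct of $T(V)$ gives
$$\begin{aligned}F(ff')={}&(Ff)f'+fFf'-\sum_i(\partial_{v_i}f)\,\partial_{|f|^{-1}v^i}f'\\&-\sum_i(g_i^{-1}\partial'_{v_i}f)\,\partial'_{v^i}f' .\end{aligned}\tag{4}$$
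The two sums are the terms in which $s$ takes one argument from each factor. The sign of the first comes from $|\partial_{v_i}f|=g_i|f|$ and $g_i^{-1}v^i=-v^i$. In particular,
$$F(vf)=vFf+(\partial_v-\partial'_v)f\qquad(v\in V). \tag{5}$$

Define $Z=Z_1+Z_2+Z_3+Z_4$ on $\mathcal B$ by
$$\begin{aligned}Z_1f&=\sum_i v_i\,\partial_{v^i}f,& Z_2f&=\sum_i v_i\,\partial'_{v^i}f,\\ Z_3f&=\sum_i(g_i\partial'_{v^i}f)\,v_i,& Z_4f&=-\sum_i(\partial_{v^i}f)(|f|^{-1}v_i).\end{aligned}$$

**Proposition 2.** *On $\mathcal B^n$ we have $[F,E]+Z=2\kappa n$.*

*Proof.* Let $v\in V_g$, and write $v$ also for left multiplication by $v$. From (2) and the invariance of $r$,
$$\begin{aligned}
[Z_1,v]f&=vf+\sum_i\bigl((gv_i)v-vv_i\bigr)\partial_{v^i}f,\\
[Z_2,v]f&=vf+\sum_i\bigl(v_i(g_i^{-1}v)-vv_i\bigr)\partial'_{v^i}f,\\
[Z_3,v]f&=(gf)\,v,\\
[Z_4,v]f&=f\,(|f|^{-1}v).
\end{aligned}$$
By (3),
$$\partial_{v_i}Ev=v_iv-v(g^{-1}v_i),\qquad g_i^{-1}\partial'_{v_i}Ev=v_i(g_i^{-1}v)-vv_i .$$
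Substitute these in (4), and use the invariance of $r$ in the first sum. With Lemma 1 this gives
$$F\bigl((Ev)f\bigr)=(2\kappa-4)vf+(Ev)Ff+2vf-[Z_1+Z_2,v]f .$$
Equation (3) also gives
$$[\partial_v-\partial'_v,E]f=2vf-[Z_3+Z_4,v]f .$$
Since $E$ is a derivation, (5) now yields
$$\begin{aligned}[F,E](vf)-v[F,E]f&=F\bigl((Ev)f\bigr)-(Ev)Ff+[\partial_v-\partial'_v,E]f\\&=2\kappa\,vf-[Z,v]f .\end{aligned}$$
The operator $[F,E]+Z$ kills $1$, and $V$ generates $\mathcal B$. The result follows by induction on $n$. ∎

### 3.3. Evaluation on the volume form

Suppose that $\mathcal B$ has top degree $N$, and let $\omega$ span $\mathcal B^N$. Apply (2) to $\partial_{|v|u}(v\omega)=0$ and to $\partial'_u\bigl((|u|^{-1}v)\omega\bigr)=0$. Since $V$ is odd, we get
$$v\,\partial_u\omega=s(u,v)\,\omega=v\,\partial'_u\omega. \tag{6}$$
Thus $Z_1\omega=Z_2\omega=d\omega$.

Similarly, expand $g_i\partial'_{v^i}(\omega v_i)=0$ and $\partial_{v^i}\bigl(\omega\,(|\omega|^{-1}v_i)\bigr)=0$. For each $i$ this gives
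$$(g_i\partial'_{v^i}\omega)v_i=\omega=-(\partial_{v^i}\omega)(|\omega|^{-1}v_i).$$
Hence $Z\omega=4d\omega$.

By the perfect pairing, an element of degree less than $N$ that is killed by left multiplication by $V$ is zero. So (6) gives $\partial_u\omega=\partial'_u\omega$. Then (5) gives $vF\omega=0$ for all $v$, and so $F\omega=0$. Also $E\omega\in\mathcal B^{N+2}=0$. Applying Proposition 2 to $\omega$, we obtain
$$\kappa N=2d. \tag{7}$$

### 3.4. Estimating $\kappa$

Put $e=\dim V_b$ and take a unit vector $v\in V_b$. Write $r=\sum_{a\in X}r_a$ with $r_a\in V_a\otimes V_{a^{-1}}$. Then $\|r_a\|^2=s(r_a)=e$. The Hurwitz orbits in $X^3$ decompose $V^{\otimes3}$ into mutually orthogonal braid subrepresentations.

Let $\xi_0=\sum_{ab=ba}r_a\otimes v$. This is the component of $\xi$ on the orbits of pairwise commuting triples, so $\xi_0\in U$. We have $\tau(r_a\otimes v)=v\otimes r_a$, and therefore $\langle\tau\xi_0,\xi_0\rangle=1$. Since $3\pi\le P$ on $U$,
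$$3\|\pi\xi_0\|^2\le\|\xi_0\|^2+2. \tag{8}$$

Now let $O$ be the orbit of $(a,a^{-1},b)$ with $ab\ne ba$. Let $A\subseteq O$ consist of the triples with last entry $b$. Hurwitz moves preserve the product of a triple and the subgroup it generates. So the elements of $A$ have the form $(a',a'^{-1},b)$ with $a'b\ne ba'$.

The component $\xi_O$ has squared norm $e|A|$. A braid-invariant vector has components of equal norm on all triples of $O$. By Cauchy–Schwarz,
$$\|\pi\xi_O\|^2\le\frac{|A|}{|O|}\,e|A|=p(a,b)\,e|A|. \tag{9}$$
Summing over the orbits and using (7) proves the inequality of Theorem A.

The sets $\tau A$, $\sigma_2A$ and $\sigma_2^{-1}A$ consist of triples of the respective forms
$$(b,a',a'^{-1}),\qquad(a',a'^{-1}ba',a'^{-1}),\qquad(a',b,b^{-1}a'^{-1}b).$$
These three sets and $A$ are pairwise disjoint, as one sees from the positions at which $b$ occurs. Hence $p(a,b)\le1/4$.

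In the Woronowicz case the $\sigma_i$ permute the basis of $V^{\otimes3}$, so
$$\kappa=\sum_{a\in X}\bigl(3p(a,b)-1\bigr).$$
An element $a\ne b^{\pm1}$ that commutes with $b$ has $p(a,b)=1/3$. For $a=b^{\pm1}$, we have $p(a,b)=1$ if $b^2=1$ and $p(a,b)=2/3$ otherwise. So the commuting terms sum to $2$, and equality holds. ∎

## 4. Proof of Theorem B

Let $G=\langle X\rangle$ and assume $|X|>1$. Orthogonality gives $X=X^{-1}$. By Theorem A,
$$\sum_{a\in X,\ ab\ne ba}\bigl(1-3p(a,b)\bigr)<2. \tag{10}$$

**Case 1: the elements of $X$ are not involutions.** The group $G$ acts transitively on the set of pairs $\{x,x^{-1}\}$. Their number $n$ exceeds $1$, since $G$ is not abelian. Each $x$ fixes its own pair and moves at most three others. So it acts as a transposition or as a 3-cycle, and the image of $G$ is accordingly $S_n$ with $n\ge3$, or $A_n$ with $n\geq4$.

The stabilizer of $\{x,x^{-1}\}$ is transitive on the other pairs and preserves the set of pairs moved by $x$. Hence $n=3$ or $n=4$. Then $G/Z(G)$ embeds in $C_2\wr S_4$, so $G$ is solvable, and $|X|\in\{6,8\}$. Now (Q3) applies.

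**Case 2: $X$ consists of involutions.** Let $a,b\in X$ with $ab$ of order $n\ge3$. All reflections of the dihedral group $\langle a,b\rangle$ lie in $X$. Index them by $\mathbb Z/n$, so that $\sigma(x,y)=(2x-y,x)$.

A triple with a given product is determined by $(u,v)=(x_1-x_2,x_2-x_3)$. The two Hurwitz moves send $(u,v)$ to $(u,u+v)$ and to $(u-v,v)$. They generate $\mathrm{SL}_2(\mathbb Z/n)$, so
$$p(a,b)=1/|\mathbb P^1(\mathbb Z/n)| .$$
This equals $1/4,\ 1/6,\ 1/6,\ 1/12$ for $n=3,4,5,6$, and is at most $1/6$ for $n\ge7$.

For $n=5$ or $n\ge7$, the sum (10) contains $\varphi(n)\ge4$ terms that are each at least $1/2$. For $n=6$ it contains terms with total $2\cdot\frac34+2\cdot\frac14=2$. Therefore $n\le4$.

Let $k_n$ be the number of $a\in X$ for which $ab$ has order $n$. The numbers $k_3$ and $k_4$ are even, because of the pairing $a\mapsto bab$. By (10),
$$k_3/4+k_4/2<2 .$$
If $k_3=0$, then $G$ is a 2-group by Baer's theorem. A nilpotent group generated by one conjugacy class is cyclic, so this is impossible.

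Suppose $k_4\ne0$. Then $k_3=k_4=2$, and $X$ is partitioned into triples, each generating an $S_3$. If $ab$ has order $4$, then $bab$ is different from $a$ and commutes with it. So $b$ moves the triple of $a$ to a different triple, and hence moves at least six elements. This contradicts $k_3+k_4=4$.

Thus any two elements of $X$ commute or satisfy $aba=bab$, and each fails to commute with at most six others. Such classes are covered by the rack classification of Graña, Heckenberger and Vendramin [GHV]. Those consisting of involutions are the transpositions of $S_3$, $S_4$ and $S_5$. ∎

**General calculi with a metric.** Let $C=C^{-1}$ be any conjugation-stable generating set. Join two classes in $C$ if they do not commute elementwise. Then $\Lambda(G,C)$ is the graded tensor product of the algebras of the connected components. Components with at least two classes are covered by [HV1, HV2]. A component consisting of one non-central class is real, since otherwise it would be joined to its inverse class. Theorem B applies to it. This completes the classification of standard bicovariant calculi with both a metric and a volume form.

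## 5. A criterion in characteristic 2

Let $X$ be a conjugacy class of $G$ and let $z\in G$ be an involution. Call $h\in G$ **$z$-admissible** if $z\in\langle h\rangle$ and
$$h=xy\quad\text{for some }x,y\in X\text{ with }C_G(x)\cap\langle h\rangle=1 .$$

**Proposition 3.** *Let $V$ be odd, with support $X$ and $\dim\mathcal B(V)<\infty$. Then there is a Yetter–Drinfeld module $W$ over $\overline{\mathbb F}_2\,C_G(z)$ with $\dim\mathcal B(W)<\infty$ whose support contains every $z$-admissible element.*

Reduction to positive characteristic follows [HMV]. The functor $\Phi$ below is the case $p=2$ of the functor in [AAHLRV, §2].

*Proof.* Realize $V$ over a number field, and reduce a graded $G$-stable lattice at a prime above $2$. This gives a module $\bar V$ over $k=\overline{\mathbb F}_2$. The ranks of the symmetrizers cannot increase under reduction, so $\bar{\mathcal B}=\mathcal B(\bar V)$ is finite-dimensional.

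For a Yetter–Drinfeld module $Y$ over $kG$, put
$$\Phi(Y)=\ker(1+z)/\operatorname{im}(1+z).$$
Components of degree outside $C_G(z)$ are permuted freely by $z$ and contribute nothing. So $\Phi(Y)$ is a Yetter–Drinfeld module over $C_G(z)$.

Every $k\langle z\rangle$-module is the sum of a trivial module and a free module. Hence the natural map $\Phi(Y)\otimes\Phi(Y')\to\Phi(Y\otimes Y')$ is an isomorphism. It commutes with the braidings. Thus $\Phi(\bar{\mathcal B})$ is a finite-dimensional connected graded braided Hopf algebra.

Its primitive elements of degree two form the submodule
$$W=\ker\bigl(\Phi(\bar{\mathcal B}^2)\to\Phi(\bar V\otimes\bar V)\bigr),$$
where the map is induced by the inclusion of $\bar{\mathcal B}^2=(1+c)(\bar V\otimes\bar V)$. The subalgebra generated by $W$ surjects onto $\mathcal B(W)$, so $\dim\mathcal B(W)<\infty$.

Let $h=xy$ be $z$-admissible, of order $n$. The square of the Hurwitz move acts on $(x,y)$ as conjugation by $h$, so its orbit has length $n$. Since $n$ is even, the Hurwitz orbit of $(x,y)$ has length $2n$.

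Oddness implies that $c^2$ acts as $h$ on $(\bar V\otimes\bar V)_h$. Thus $z$ acts there as $c^n$. Let $Y$ be the sum of the spaces $\bar V_{x'}\otimes\bar V_{y'}$ over the Hurwitz orbit of $(x,y)$. It is a $k[c]$-direct summand of $(\bar V\otimes\bar V)_h$, and it is free over $k[c]/(c^{2n}-1)$.

Choose $f\in Y\setminus(1+c)Y$, and put $m=(1+z)f$. Then $m\in(1+c)Y\subseteq\bar{\mathcal B}^2$, and $m$ is fixed by $z$. Its class in $\Phi(\bar V\otimes\bar V)$ is zero.

Suppose its class in $\Phi(\bar{\mathcal B}^2)$ were also zero. Then $m=(1+z)(1+c)f'$ for some $f'\in Y$. By freeness,
$$f+(1+c)f'\in\ker(1+z)|_Y=(1+z)Y\subseteq(1+c)Y,$$
contrary to the choice of $f$. Hence $W_h\ne0$. ∎

**Corollary 4.** *Let $V$ be odd with support $X$. Then $\dim\mathcal B(V)=\infty$ in each of the following situations.*

(a) *There is a quaternion subgroup $Q_8$ with centre $\langle z\rangle$ whose elements of order 4 are $z$-admissible.*

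(b) *There is a quasisimple subgroup $K\le C_G(z)$ containing two non-central $z$-admissible elements of different orders.*

*Proof.* Otherwise, take $W$ as in Proposition 3. In (a), the three non-central classes of $Q_8$ contradict (Q2). In (b), each of the two classes generates $K$ and has more than four elements, which contradicts (Q1). ∎

## 6. Proof of Theorem C

Let $G$ be non-abelian simple. Suppose that $V$ is a simple Yetter–Drinfeld module with support $X=x^G$ and $\dim\mathcal B(V)<\infty$. We must reach a contradiction in the open cases listed in Section 1.

**Lemma 5.** *$V$ is odd. In particular, $x$ has even order.*

*Proof.* The element $x$ acts on $V_x$ by a scalar $\zeta$. We have $\zeta\ne1$, since otherwise a nonzero $v\in V_x$ generates a polynomial ring.

Consider the finite-dimensional Hopf algebra $\mathcal B(V)\#\mathbb CG$. Radford's formula [R] expresses $S^4$ as conjugation by a grouplike element $a\in G$, composed with the dual conjugation by a character $\alpha$. This character kills the nilpotent ideal generated by $V$ and is trivial on the perfect group $G$. So it is the counit.

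Since $S^4$ fixes $G$ pointwise, $a\in Z(G)=1$. Thus $S^4=1$. But $S^2v=\zeta^{-1}v$ for $v\in V_x$, so $\zeta=-1$. ∎

### 6.1. The groups $\mathrm{PSL}_2(q)$, $q\ge4$

We show that $V$ is orthogonal.

If $x$ is an involution, its centralizer is dihedral or elementary abelian. So the irreducible representation $V_x$ carries a nondegenerate invariant symmetric form. Its $G$-translates give the required form on $V$.

Otherwise, $T=C_G(x)$ is cyclic and is inverted by an involution $j$, and $V_x=\mathbb Cv$. The tensor
$$\sum_{g\in G/T}gv\otimes gjv$$
is well defined, invariant, nondegenerate and of trivial degree. The substitution $g\mapsto gj$ shows that it is symmetric. Its inverse is the required form.

By Theorem B, $G=G/Z(G)$ is one of $1,S_3,S_4,S_5$. This is a contradiction.

### 6.2. The Steinberg groups

Let $G$ be $\mathrm{PSU}_n(q)$ with $n\ge3$, $\mathrm P\Omega^-_{2n}(q)$ with $n\ge4$, ${}^3D_4(q)$ or ${}^2E_6(q)$. Let $p$ be the characteristic. For standard facts about these groups we refer to [MaTe].

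By [ACG4, ACG5], no non-semisimple class supports a finite-dimensional Nichols algebra, except possibly the transvections in $\mathrm{PSU}_n(q)$ with $q$ even. For $q\ge4$, a transvection lies in a subgroup $\mathrm{SL}_2(q)$, which is excluded by §6.1. For $q=2$ we have $n\ge4$, and a transvection lies in a subgroup $\mathrm{Sp}_4(2)\cong S_6$. This is excluded because $S_6$ collapses [AAHLRV].

So $x$ is semisimple. By Lemma 5, $q$ is odd. Write $G=\mathbf G^{\mathsf F}/Z(\mathbf G^{\mathsf F})$, with $\mathbf G$ simply connected and $\mathsf F$ its Frobenius map.

**Step 1: $x$ lies in no proper parabolic subgroup.**

Suppose that a lift of $x$ lies in a maximal $\mathsf F$-stable proper parabolic subgroup, with unipotent radical $\mathbf Q$. Choose an $\mathsf F$-stable maximal torus of the parabolic containing this lift. Let $k$ be the number of roots $\alpha$ of $\mathbf Q$ with $\alpha(x)\ne1$. For $Q=\mathbf Q^{\mathsf F}$ we have $|Q:C_Q(x)|=q^k$.

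The roots of $\mathbf Q$ generate the root lattice, so $k\ge1$. Suppose that $k=1$. The unique root $\alpha$ with $\alpha(x)\neq1$ is then fixed by $\mathsf F$. We get a contradiction by writing $\alpha$ as an integer combination of other roots of $\mathbf Q$.

*Type $A$.* The Levi blocks have sizes $m,\ n-2m,\ m$. Since $\alpha=e_i-e_j$ is fixed by $\mathsf F$, it joins the two outer blocks. If the middle block contains an index $l$, then $\alpha=(e_i-e_l)+(e_l-e_j)$. Otherwise $m\ge2$. With other indices $i',j'$ from the blocks of $i,j$, we have
$$\alpha=(e_i-e_{j'})+(e_{i'}-e_j)-(e_{i'}-e_{j'}).$$

*Types $D$ and $E_6$.* The roots of $\mathbf Q$ are those on which some linear function $\lambda$ is positive. The root $\alpha$ lies in a subsystem of type $D_4$. So there are roots $\beta_1,\beta_2,\beta_3$, orthogonal to $\alpha$ and to each other, such that all $\frac12(\alpha\pm\beta_1\pm\beta_2\pm\beta_3)$ are roots. Arrange that $\lambda(\beta_1)\ge\lambda(\beta_2)\ge\lambda(\beta_3)\ge0$. If $\lambda(\beta_1)=0$, then all these half-sums are roots of $\mathbf Q$, and $\alpha$ is the sum of two of them. If $\lambda(\beta_1)>0$, use
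$$\alpha=\tfrac12(\alpha+\beta_1+\beta_2-\beta_3)+\tfrac12(\alpha+\beta_1-\beta_2+\beta_3)-\beta_1 .$$

Hence $k\ge2$. By coprime action, $Q=[Q,x]C_Q(x)$. The solvable group $H=[Q,x]\langle x\rangle$ is therefore generated by the class $x^H=x^Q$. This class has $q^k\ge9$ elements, contradicting (Q3). This proves Step 1.

By the Borel–Tits theorem, it follows that $C_G(x)$ has order prime to $p$. Thus $x$ is regular semisimple.

**Step 2: reduction to the centralizer of an involution.**

Let $K\cong\mathrm{SL}_2(q)$ be the subgroup attached to the highest root, and let $z$ be its central involution. The group $K$ contains a $Q_8$.

Gow's theorem [G] states that, in a finite simple group of Lie type, the product of any two regular semisimple classes contains every nontrivial semisimple element. So each element of order 4 in $Q_8$ lies in $X\cdot X$. If $X\cap C_G(z)$ were empty, all these elements would be $z$-admissible, contradicting Corollary 4(a). We may therefore assume that $x\in C_G(z)$.

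**Step 3: all groups except $\mathrm{PSU}_3(q)$ and $\mathrm{PSU}_4(q)$.**

We first find commuting subgroups $K\cong\mathrm{SL}_2(q)$ and $L$, with $L$ quasisimple, such that $x$ normalizes both and acts on $K$ as an element $t\in\mathrm{PGL}_2(q)$.

- For ${}^2E_6(q)$ and ${}^3D_4(q)$, the centre of $\mathbf G^{\mathsf F}$ has odd order, so $x$ lifts to $C_{\mathbf G}(z)$. This centralizer is connected, of type $A_1A_5$ or $A_1^4$. Take $L$ to be the image of $\mathrm{SU}_6(q)$ or of $\mathrm{SL}_2(q^3)$.

- For $\mathrm{PSU}_n(q)$ with $n\ge5$, the eigenspaces of $z$ have the different dimensions $2$ and $n-2$, so $x$ preserves them. Take $L=\mathrm{SU}_{n-2}(q)$.

- For $\mathrm P\Omega^-_{2n}(q)$, the eigenspaces of $z$ are a 4-space $Y$ of plus type and its complement, of minus type. So a lift of $x$ to $\Omega^-_{2n}(q)$ preserves $Y$. Suppose it has determinant $-1$ on $Y$. Then it has both eigenvalues $\pm1$. The corresponding eigenspaces in the full module are even-dimensional, and they are anisotropic by Step 1, so they are planes. Their sum is a 4-space of plus type on which the determinant is $1$, and we replace $Y$ by it. In either case, take $K$ to be a factor $\mathrm{SL}_2(q)$ of $\Omega(Y)$, and take $L=\Omega(Y^\perp)$.

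Since $p\nmid|C_G(x)|$, the element $x$ acts nontrivially on both $K$ and $L$. In particular, $[L,x]=L$.

Next, $t$ has a $\mathrm{PSL}_2(q)$-conjugate $t'\ne t$ that commutes with it. To see this, place $t$ in a cyclic torus $T$ of order $q\pm1$. The normalizer of $T$ is dihedral, and $T\cdot\mathrm{PSL}_2(q)=\mathrm{PGL}_2(q)$. If $t^2\ne1$, take $t'=t^{-1}$. If $t^2=1$, take an involution of $N(T)\setminus T$ in the same coset of $\mathrm{PSL}_2(q)$ as $t$; involutions in the same coset are conjugate.

Choose $x'\in x^K$ inducing $t'$, and put $H=\langle L,x,x'\rangle$. The image of $H$ in $\operatorname{Aut}K$ is abelian, so $x^H\ne x'^H$. The elements $x$ and $x'$ act in the same way on $L$, so each of these two classes generates a subgroup containing $L$. Hence the two classes generate $H$ and do not commute elementwise. Finally, $|x^H|\ge|x^L|>4$. This contradicts (Q1). Compare [AC, Theorem 2.3] for a similar use of quasisimple subgroups.

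**Step 4: $\mathrm{PSU}_n(q)$ with $n=3,4$.**

Lift $x$ to $\tilde x\in\mathrm{SU}_n(q)$. By Step 1, $\tilde x$ has distinct eigenvalues, and the natural module is an orthogonal sum of nondegenerate irreducible $\langle\tilde x\rangle$-modules. Such summands have odd dimension.

Since $x$ centralizes $z$, either $\tilde x$ preserves a plane, or $n=4$ and $\tilde x$ is conjugate to $-\tilde x$. Each alternative rules out a summand of dimension 3. Thus
$$\tilde x=\operatorname{diag}(a_1,\dots,a_n)$$
in an orthonormal basis, with distinct $a_i$ satisfying $a_i^{q+1}=1$. If $q=3$, the determinant condition forces $n=3$ and $\{a_i\}=\{1,\pm\sqrt{-1}\}$. In that case we take $a_1=1$.

Let $L=\mathrm{SU}_2(q)$ act on the first two coordinates. Let $x'\in X$ be obtained by exchanging $a_2$ and $a_3$, and put $H=L\langle x,x'\rangle$.

We have $[L,x]=[L,x']=L$. For $q>3$ this holds because $L$ is quasisimple. For $q=3$ it holds because both elements induce 4-cycles in $\operatorname{Aut}L\cong S_4$. Since $x$ and $x'$ commute, $x^H=x^L$, and this class has $q(q-1)>4$ elements.

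By (Q1), we must have $x'\in x^L$. So $\tilde x'=\mu\, l\tilde xl^{-1}$ for some $l\in L$ and some scalar $\mu$. The third coordinate gives $a_2=\mu a_3$, so $\mu\ne1$. If $n=4$, the fourth coordinate gives $\mu=1$, a contradiction. If $n=3$, multiplication by $\mu$ permutes the three eigenvalues cyclically. Then $x$ has order 3, contradicting Lemma 5.

### 6.3. The groups $Fi_{22}$, $B$ and $M$

By [AFGV2, FV], only the following classes need to be considered.

- In $Fi_{22}$: 22A, 22B.
- In $B$: 2A, 46A, 46B.
- In $M$: 32A, 32B, 46A, 46B, 92A, 92B, 94A, 94B.

The class 2A of $B$ contains the 3-transpositions of a subgroup $Fi_{23}$. That group collapses [AFGV2], so this class is excluded.

For the other classes, take $z$ in class 2A. Its centralizer contains a quasisimple group $K$ with centre $\langle z\rangle$. Let $u\in K$ have either of the two prime orders listed below, and put $h=zu$. The data are from [Atlas].

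| $G$ | bound on $\lvert C_G(x)\rvert$ | $K$ | $\lvert G:C_G(z)\rvert$ | order of $u$ | $\lvert C_G(u)\rvert$ | least degree $>1$ |
|---|---|---|---|---|---|---|
| $Fi_{22}$ | 22 | $2.U_6(2)$ | 3510 | 7, 11 | 42, 22 | 78 |
| $B$ | 46 | $2.{}^2E_6(2)$ | $>10^{10}$ | 17, 19 | 68, 38 | 4371 |
| $M$ | 184 | $2.B$ | $>10^{19}$ | 31, 47 | 186, 94 | 196883 |

Every nontrivial irreducible character $\chi$ satisfies
$$|C_G(x)|\cdot\frac{|\chi(h)|}{\chi(1)}<\frac12. \tag{11}$$
For $B$ and $M$ this follows from $|\chi(h)|\le|C_G(u)|^{1/2}$. For $Fi_{22}$ the same bound covers all degrees at least 429. The only other nontrivial character has degree 78, and it takes the value $\pm1$ at $h$.

By Frobenius's formula, the number of pairs in $X\times X$ with product $h$ is
$$\frac{|G|}{|C_G(x)|^2}\sum_\chi\frac{\chi(x)^2\,\overline{\chi(h)}}{\chi(1)} .$$
Use (11), the identity $\sum_\chi|\chi(x)|^2=|C_G(x)|$, and the table. The number of pairs exceeds
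$$\frac{|G|}{2|C_G(x)|^2}>2|C_G(z)|>|C_G(z)|+|C_G(u)| .$$

A pair with product $h$ is determined by its first entry. So for some such pair, the first entry centralizes neither $z$ nor $u$. Thus $h$ is $z$-admissible. This holds for both choices of the order of $u$, which contradicts Corollary 4(b).

All the open cases have now been excluded, and Theorem C follows. ∎
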